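\documentclass[reqno,11pt,centertags]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\db}{\bar\partial}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}

\allowdisplaybreaks \numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\title{On the Corona Problem in Plane Domains: Uniformly Disconnected Boundaries and Square Cantor Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the corona theorem in the complement of an arbitrary uniformly disconnected compact set in the plane. In particular, it holds outside the Cartesian square of the middle-thirds Cantor set. The set need not lie on a rectifiable curve, and nothing is assumed about its size or about the Green function. The proof compares Cauchy integrals with $L^1$ norms at all scales.
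\end{abstract}

\section{Introduction}

Carleson's corona theorem \cite{C62} has been extended to many infinitely connected plane domains, while Cole showed that it fails on some Riemann surfaces, see \cite{GAM}. We begin with a short account of the plane case and fix the notation along the way.

Let $E\subset\bbC$ be a compact set with connected complement $\Omega=\bar\bbC\setminus E$. For $a,b\in\bbC^n$ we write $a\cdot b=\sum a_kb_k$, and $|a|$ is the Euclidean norm.

\begin{definition}
The \textit{corona theorem holds} in $\Omega$ if for every holomorphic map $f:\Omega\to\bbC^n$ with
\begin{equation}\label{data}
0<\delta\le |f(z)|\le 1,\quad z\in\Omega,
\end{equation}
there is a bounded holomorphic map $g:\Omega\to\bbC^n$ such that $f\cdot g=1$.
\end{definition}

Equivalently, $\Omega$ is dense in the maximal ideal space of $H^\infty(\Omega)$.

Behrens \cite{BEH} treated domains obtained by removing a sparse sequence of discs. Carleson \cite{C83} proved the corona theorem for homogeneous sets $E\subset\bbR$, and Jones and Marshall \cite{JM} related the problem to the critical points of the Green function. On the real axis the answer is complete.

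\begin{theorem}[Garnett--Jones \cite{GJ}]
The corona theorem holds in $\bar\bbC\setminus E$ for every compact $E\subset\bbR$.
\end{theorem}

The proof uses the symmetry $f(z)\mapsto\overline{f(\bar z)}$. Moore \cite{MO} extended the result to subsets of $C^{1+\alpha}$ curves, and NewDelman \cite{ND} treated homogeneous subsets of Lipschitz graphs.

Away from such curves the standard test case is a \textit{square Cantor set}. Given $q_k\in(0,1/2)$, we start with $[0,1]$ and at the $k$-th step keep, in each interval, the two end intervals of relative length $q_k$. Let $\mathcal C$ be the resulting Cantor set and let
\begin{equation}\label{cantor}
E=\mathcal C\times\mathcal C .
\end{equation}
The result closest to ours is due to Handy \cite{HAN}. He proved the corona theorem for \eqref{cantor} when the gaps close up, namely when $1-2q_k=o(1/\log\log k)$. To the best of our knowledge the following question has remained open.
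\begin{itemize}
\item Does the corona theorem hold for \eqref{cantor} with $q_k=1/3$, or with any other constant ratio $q\in(1/4,1/2)$?
\end{itemize}
For $q\le 1/4$ the set is removable. With variable ratios it can be non-removable although its analytic capacity has zero density at every point. So there is a second question.
\begin{itemize}
\item Can one dispense with all thickness assumptions, as on the real axis?
\end{itemize}

We answer both questions affirmatively, for the following class of sets \cite{DS}.

\begin{definition}
A compact set $E$ is \textit{uniformly disconnected} with constant $\eta\in(0,1]$ if every finite chain $x_0,\dots,x_m\in E$ satisfies
\begin{equation}\label{ud}
\max_i|x_i-x_{i-1}|\ge\eta|x_m-x_0|.
\end{equation}
\end{definition}

\begin{theorem}\label{main}
Let $E$ be uniformly disconnected with constant $\eta$. Then the corona theorem holds in $\Omega=\bar\bbC\setminus E$. Under \eqref{data} there is a solution with $|g|\le C\delta^{-\gamma}$, where $\gamma=\gamma(\eta)$ and $C=C(\eta,n)$.
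\end{theorem}

The problem for general plane domains is not settled here.

The main step is an inequality which replaces the Carleson measure estimate for $|f'|^2(1-|z|)$ in the disc. Set $G=\bbC\setminus E$ and
$$
\rho(z)=\dist(z,E),\qquad \omega_f(z)=\diam f\bigl(D(z,\rho(z)/16)\bigr).
$$
Integrals without a differential are taken with respect to area.

\begin{theorem}\label{hardy}
Let $E$ be as in Theorem \ref{main}. There are $L$ and $C$, depending only on $\eta$, such that
\begin{equation}\label{hardyeq}
\int_G\frac{\omega_f^{\,L}}{\rho}\,|\psi|\le C\int_G|\db\psi|
\end{equation}
for all $\psi\in C_c^\infty(G)$ and all $f\in H^\infty(\Omega)$ with $|f|\le1/2$.
\end{theorem}

Our approach shares its $L^1$ point of view with Yuditskii's work on the Direct Cauchy Theorem in Widom domains \cite{YU}. There the Cauchy formula is tested by an $L^1$ extremal problem, and equality between a Cauchy integral and an $L^1$ norm fixes the argument of the integrand \cite[Sect.~2]{YU}. If the formula fails, the extremal function yields a combination with no jump on $E$. This combination is an entire function, and it is excluded by a growth argument \cite[Sect.~6]{YU}.

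Analogues of both steps appear here locally, and for all the functions $P(f)\psi$ at once, $P$ being a polynomial. The extremal problem is stated in Sect.~\ref{secl1}. In Sect.~\ref{secdef} we take the vector of their Cauchy integrals around each piece of $E$ and observe that the defects in the triangle inequality are summable. Where the defect is small, these vectors have almost the same direction. Then some $P(f)\psi$ is almost entire, and this forces $f$ to be almost constant, Sect.~\ref{secstr}. Theorems \ref{hardy} and \ref{main} are proved in the last two sections.

Several ingredients are borrowed. The reduction to a $\db$-equation and its treatment by duality are due to H\"ormander \cite{HOR} and Wolff, see \cite[Ch.~VIII]{GAR}. The stopping time in Sect.~\ref{seccor} is of the kind introduced in \cite{C62}. Cauchy integrals around the squares of a Cantor set were compared by Garnett \cite{G70}. Sorting the steps of a vector-valued martingale by the defect in the triangle inequality is a device of Ayoush, Stolyarov and Wojciechowski \cite{ASW}, who build on Janson \cite{JAN}.

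\section{$L^1$ extremal problem and the Bezout equation}\label{secl1}

Let $f$ satisfy \eqref{data}. For $\Psi\in C_c^\infty(G,\bbC^n)$ we put
$$
\psi_{jk}=f_j\Psi_k-f_k\Psi_j .
$$
If $f(z)\cdot a=1$, then at the point $z$, for every $b\in\bbC^n$,
\begin{equation}\label{alg}
\sum_{j,k}a_jb_k\psi_{jk}=\Psi\cdot b-(f\cdot b)\,\Psi\cdot a .
\end{equation}
The same identity connects $\db\psi_{jk}$ with $\db\Psi$. Fix a bounded, locally Lipschitz map $g^0:G\to\bbC^n$ with $f\cdot g^0=1$.

\begin{problem}\label{pr}
Find
$$
M=\sup\Bigl\{\Bigl|\int\Psi\cdot\db g^0\Bigr|:\ \Psi\in C_c^\infty(G,\bbC^n),\ \sum_{j,k}\int|\db\psi_{jk}|\le1\Bigr\}.
$$
\end{problem}

\begin{theorem}\label{dual}
The equation $f\cdot g=1$ has a bounded holomorphic solution if and only if $M<\infty$. In this case one can take $|g_k|\le\sup|g^0|+2nM$.
\end{theorem}

\begin{proof}
If $g$ is a solution, then by \eqref{alg}
$$
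\int\Psi\cdot\db g^0=\int(g-g^0)\cdot\db\Psi=\sum_{j,k}\int g^0_jg_k\,\db\psi_{jk},
$$
so $M<\infty$. Conversely, if $M<\infty$, the Hahn--Banach theorem gives measurable functions $b_{jk}$ with $|b_{jk}|\le M$ and
$$
-\int g^0\cdot\db\Psi=\sum_{j,k}\int b_{jk}(f_j\db\Psi_k-f_k\db\Psi_j)
$$
for all $\Psi$. By Weyl's lemma $g_k=g^0_k+\sum_j(b_{jk}-b_{kj})f_j$ is holomorphic in $G$. It is bounded, so it extends to infinity. Finally $f\cdot g=f\cdot g^0=1$.
\end{proof}

\section{Cauchy integrals around clusters. Defect in the triangle inequality}\label{secdef}

From now on $E\ne\emptyset$ satisfies \eqref{ud}, the map $f:\Omega\to\bbC^n$ is holomorphic with $|f|\le1/2$, and $\psi\in C_c^\infty(G)$ is scalar. Constants $C,c>0$ may depend on $\eta$, $n$ and the integer parameters in the statement at hand, but not on $f$, $\psi$ or the clusters.

Fix $s>0$ and put $\lambda=1/16$. For $k\in\bbZ$, call two points of $E$ equivalent if they are joined by a chain in $E$ with steps at most $s\lambda^k$. The classes $Q$ are the \textit{clusters} of generation $k$, and we write $r_Q=s\lambda^k$. Clusters of different generations are regarded as different, even if they coincide as sets. By \eqref{ud}, $\diam Q\le r_Q/\eta$. Distinct clusters of one generation are at distance at least $r_Q$.

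The clusters form a tree. We denote by $\hat Q$ the parent of $Q$ and by $\ch Q$ the set of its children. We write $R\preceq Q$ if $R$ is $Q$ or a descendant of $Q$. Comparing areas, we see that
\begin{equation}\label{count}
\text{a cluster has at most $C\lambda^{-2j}$ descendants $j$ generations below it.}
\end{equation}

The sets $U_Q=\{z:\dist(z,Q)<r_Q/2\}$ of one generation are disjoint, and $\rho(z)=\dist(z,Q)$ in $U_Q$. We need three shells $A_Q\subset A_Q^+\subset V_Q$:
\begin{align*}
A_Q&=\{z\in U_Q:\ r_Q/8\le\rho(z)\le r_Q/4\},\\
A_Q^+&=\{z\in U_Q:\ r_Q/16\le\rho(z)\le 3r_Q/8\},\\
V_Q&=\{z\in U_Q:\ \rho(z)\ge r_Q/128\}.
\end{align*}
Note that $A_Q\subset V_{\hat Q}$, and that a point belongs to at most two sets $V_Q$.

Let $\phi_Q$ be the function of $\dist(z,Q)$ which equals $1$ on $[0,r_Q/8]$, equals $0$ on $[r_Q/4,\infty)$ and is linear in between. Its gradient is supported in $A_Q$ and is bounded by $8/r_Q$. The functions
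$$
\theta_Q=\phi_Q-\sum_{R\in\ch Q}\phi_R
$$
are nonnegative, are supported in $V_Q$, and sum to $1$ in $G$.

A \textit{subtree with top $T$} is a set $Z\ni T$ of clusters $Q\preceq T$ which contains the parent of each of its elements other than $T$. Let $\partial Z$ consist of the children of elements of $Z$ which are not in $Z$. Then
\begin{equation}\label{part}
\phi_T=\sum_{Q\in Z}\theta_Q+\sum_{Q\in\partial Z}\phi_Q\quad\text{in }G.
\end{equation}

We put $\omega_Q=\diam f(V_Q)\le 1$ and fix a value $p_Q\in f(A_Q)$. The next lemma reflects the fact that $\Omega$ is a uniform domain \cite{MAC}.

\begin{lemma}\label{three}
There is $\kappa=\kappa(\eta)\in(0,1/2]$ such that
\begin{equation}\label{tc1}
\omega_Q\le2\,\omega_f(z)^\kappa,\quad z\in V_Q.
\end{equation}
If $W$ lies $i$ generations below $R$, then
\begin{equation}\label{tc2}
\omega_W\le4\,\omega_R^{\kappa^i}.
\end{equation}
\end{lemma}

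\begin{proof}
Let $z,w\in V_Q$. In a square grid with side $t=\eta r_Q/4096$, mark the closed squares at distance at most $t$ from $E$. By \eqref{ud}, each component of their union has diameter at most $12t/\eta<r_Q/256$. Fill in the holes of these components and keep the maximal resulting sets. They are disjoint, they have connected boundaries, and they contain neither $z$ nor $w$. Follow the segment $[z,w]$, going around each of these sets along its boundary. We obtain a path from $z$ to $w$ which lies in $D(z,Cr_Q)$ and on which $\rho\ge t$.

A shortest chain $z=z_0,\dots,z_m=w$ of points of this path with steps at most $t/16$ has $m\le C(\eta)$. Let $m_l$ be the supremum of $|f-f(z)|$ in $D(z_l,t/16)$. Then $m_0\le\omega_f(z)$. The three circles theorem with radii $t/16$, $t/8$, $t$ gives $m_{l+1}\le m_l^{3/4}$. This proves \eqref{tc1}.

If $W\in\ch R$, take $z\in A_W$ with $\rho(z)=r_W/4$. Then $\omega_f(z)\le\omega_R$, so $\omega_W\le2\omega_R^\kappa$. Iteration gives \eqref{tc2}.
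\end{proof}

Let $\mathbf f=(f^\alpha)_{\alpha\in\bbZ_+^n}$ be the vector of all monomials in $f$. It belongs to $\ell^2$, and $|\mathbf f|\le2$. For a polynomial $P=\sum P_\alpha w^\alpha$ let $\|P\|$ be the $\ell^2$ norm of its coefficients. For $v\in\ell^2$ let $v(P)=\sum v_\alpha P_\alpha$. In particular, $|P(f)|\le2\|P\|$. We define
$$
N_Q=\frac1{r_Q}\int_{A_Q}|\psi|,\qquad \sigma_Q=\int\theta_Q|\db\psi|,\qquad
v_Q=\int\phi_Q\,\mathbf f\,\db\psi=-\int\mathbf f\,\psi\,\db\phi_Q .
$$
Thus $v_Q$ is a smoothed Cauchy integral of $\mathbf f\psi$ around $Q$, and
\begin{equation}\label{flux}
|v_Q(P)|\le CN_Q\sup_{A_Q}|P(f)|,\qquad |v_Q|\le CN_Q.
\end{equation}
Only finitely many of $N_Q$, $\sigma_Q$, $v_Q$ are nonzero. Write $v_Q=|v_Q|u_Q$ with a unit vector $u_Q$, chosen arbitrarily if $v_Q=0$.

The \textit{defect} at $Q$ and its weighted sum are
$$
e_Q=\sum_{R\in\ch Q}|v_R|+3\sigma_Q-|v_Q|,\qquad e_Q^*=\sum_{R\preceq Q}\frac{r_R}{r_Q}\,e_R .
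$$
By the triangle inequality $e_Q\ge\sigma_Q$. The sum of the defects telescopes:
\begin{equation}\label{sume}
\sum_Qe_Q=3\int|\db\psi|,\qquad \sum_Qe^*_Q\le6\int|\db\psi| .
\end{equation}

\begin{lemma}\label{defect}
Let $Z$ be a subtree with top $T$, and let $e(Z)=\sum_{Q\in Z}e_Q$. Then
$$
\sum_{Q\in\partial Z}|v_Q|\le|v_T|+e(Z),\qquad \sum_{Q\in\partial Z}|v_Q|\,|u_Q-u_T|^2\le2e(Z).
$$
\end{lemma}

\begin{proof}
We have $e(Z)=\sum_{\partial Z}|v_Q|+3\sum_Z\sigma_Q-|v_T|$, which gives the first inequality. By \eqref{part},
$$
|v_T|=\Re\langle v_T,u_T\rangle\le\sum_{\partial Z}|v_Q|\Re\langle u_Q,u_T\rangle+2\sum_Z\sigma_Q .
$$
It remains to use $|u_Q-u_T|^2=2-2\Re\langle u_Q,u_T\rangle$.
\end{proof}

The direction $u_Q$ controls the value $p_Q$ in the following sense.

\begin{lemma}\label{jump}
Let $K\ge1$ be an integer and $y_Q=N_Q\omega_Q^K$. For every subtree $Z$ with top $T$,
$$
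\sum_{Q\in\partial Z}|p_Q-p_T|^{4K}|v_Q|\le C\Bigl(e(Z)+y_T+\sum_{Q\in\partial Z}y_Q\Bigr).
$$
\end{lemma}

\begin{proof}
Let $\Lambda(t)$ be the polynomial of degree $2K-1$ such that $t^K$ divides $\Lambda$ and $(1-t)^K$ divides $1-\Lambda$. Take $Q\in\partial Z$ with $\Delta=|p_Q-p_T|\in(0,1]$ and put
$$
B(w)=\Lambda\bigl(\Delta^{-2}(w-p_T)\cdot\overline{(p_Q-p_T)}\bigr).
$$
The sum of the moduli of the coefficients of $B$ is at most $C\Delta^{-2K}$. For $|w|\le1/2$,
$$
|B(w)|\le C\Delta^{-2K}|w-p_T|^K,\qquad |1-B(w)|\le C\Delta^{-2K}|w-p_Q|^K .
$$

Let $\|P\|=1$. Then $\|PB\|\le C\Delta^{-2K}$, and \eqref{flux} gives
$$
|v_Q(P-PB)|\le C\Delta^{-2K}y_Q,\qquad |u_T(PB)|\le C\Delta^{-2K}\beta .
$$
Here $\beta=\min(1,y_T/|v_T|)$, and $\beta=1$ if $v_T=0$. We write
$$
v_Q(P)=|v_Q|(u_Q-u_T)(PB)+|v_Q|u_T(PB)+v_Q(P-PB)
$$
and take the supremum over $P$:
$$
\Delta^{2K}|v_Q|\le C\bigl(|v_Q|\,|u_Q-u_T|+\beta|v_Q|+y_Q\bigr).
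$$
Multiply by $\Delta^{2K}$ and apply the arithmetic--geometric mean inequality to the first term. This yields
$$
\Delta^{4K}|v_Q|\le C\bigl(|v_Q|\,|u_Q-u_T|^2+\beta|v_Q|+y_Q\bigr).
$$
Now sum over $Q$, using Lemma \ref{defect} and $\beta|v_T|\le y_T$.
\end{proof}

\section{Reduction to an entire function. Structural theorem}\label{secstr}

In this section and the next one $n=1$. We measure the singular part of $P(f)\psi$ near $Q$ by
$$
t_Q(P)=\sup\Bigl\{\Bigl|\int h\,\phi_QP(f)\,\db\psi\Bigr|:\ h\text{ holomorphic in }U_Q,\ |h|\le1\Bigr\}.
$$
Integration by parts and the definition of $\theta_Q$ give, respectively,
\begin{align}
t_Q(P)&\le CN_Q\sup_{A_Q}|P(f)|,\label{t1}\\
t_Q(P)&\le\sum_{R\in\ch Q}t_R(P)+2\|P\|\sigma_Q.\label{t2}
\end{align}
We also put
$$
\Sigma_Q(P)=\sum_{R\preceq Q}\frac{r_R}{r_Q}\bigl(|v_R(P)|+\sigma_R\bigr).
$$

\begin{lemma}\label{weak}
Let $\|P\|\le1$. Then
\begin{equation}\label{t3}
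t_Q(P)\le C\Sigma_Q(P)\le C'(|v_Q|+e_Q^*).
\end{equation}
If in addition $u_Q(P)=0$, then
\begin{equation}\label{t4}
\Sigma_Q(P)\le C\Bigl(\sqrt{|v_Q|e_Q^*}+e_Q^*\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Choose points $x_R\in R$. In $G$ we have
$$
h\phi_Q=h(x_Q)\phi_Q+\sum_{R\preceq Q,\,R\ne Q}\bigl(h(x_R)-h(x_{\hat R})\bigr)\phi_R+\sum_{R\preceq Q}\bigl(h-h(x_R)\bigr)\theta_R .
$$
By Cauchy's estimate, $|h(z)-h(w)|\le C|z-w|/r_Q$ on the support of $\phi_Q$. Hence $t_Q(P)\le C\Sigma_Q(P)$.

For $k\ge1$ let $Z_k$ consist of the clusters $R\preceq Q$ lying fewer than $k$ generations below $Q$. Then $\sum_k\lambda^ke(Z_k)\le Ce_Q^*$. By Lemma \ref{defect},
$$
\sum_{R\in\partial Z_k}|v_R(P)|\le|v_Q|+e(Z_k).
$$
If $u_Q(P)=0$, the same lemma gives
$$
\sum_{R\in\partial Z_k}|v_R(P)|\le\sum_{R\in\partial Z_k}|v_R|\,|u_R-u_Q|\le\sqrt{2e(Z_k)\bigl(|v_Q|+e(Z_k)\bigr)} .
$$
Multiply by $\lambda^k$ and sum, using the Cauchy--Schwarz inequality in the second case. Since $\sigma_R\le e_R$, both bounds for $\Sigma_Q(P)$ follow.
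\end{proof}

Next we use the minimum modulus principle to divide by $P(f)$.

\begin{lemma}\label{minmod}
For every $k\ge1$ there is an integer $a(k)\ge k$, depending only on $k$ and $\eta$, with the following property. If $\deg P\le k$ and $\|P\|=1$, then
$$
N_Q\omega_Q^{a(k)}\le C\Bigl(\frac1{r_Q}\int_{A_Q^+}|P(f)\psi|+\sigma_Q+\sigma_{\hat Q}\Bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $\omega_Q>0$ and, after scaling, that $r_Q=64$. Cover $A_Q$ by boundedly many unit discs centered in $A_Q$. Consider one of them, with center $0$, say. Then $D(0,8)\subset G$ and $D(0,3)\subset A_Q^+$.

A positive superharmonic function $u$ in $D(0,8)$ satisfies
\begin{equation}\label{super}
\int_2^3\sup_{|z|=t}u(z)\,dt\le C\inf_{|z|\le1}u(z).
\end{equation}
By the Riesz representation it is enough to check this for harmonic functions and for Green functions. If $u$ is harmonic in $D(0,4)$, it is Harnack's inequality. For the Green function with a pole $\zeta\in D(0,4)$, the integrand is at most $\log(16/|t-|\zeta||)$, while the infimum is bounded below.

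Write $P=c_0\prod_l(w-c_l)$ and $h_l=(f-c_l)/(1+|c_l|)$. Since $1=\|P\|\le|c_0|\prod(1+|c_l|)$, we have $|P(f)|\ge\prod|h_l|$. Further, $|h_l|\le1$. Considering $|c_l|\le1$ and $|c_l|>1$ separately and using \eqref{tc1}, we find
$$
\sup_{|z|\le1}|h_l|\ge\omega_f(0)/4\ge c\,\omega_Q^{1/\kappa}.
$$
Apply \eqref{super} to each $\log(1/|h_l|)$, add, and use Chebyshev's inequality. For a suitable $a(k)$ we obtain a set of radii $t\in[2,3]$, of measure at least $1/2$, such that $|P(f)|\ge c\,\omega_Q^{a(k)}$ on $|z|=t$.

Write the Cauchy--Pompeiu formula for $\psi$ in $D(0,t)$ and average over these $t$. This gives
$$
\int_{D(0,1)}|\psi|\le C\omega_Q^{-a(k)}\int_{A_Q^+}|P(f)\psi|+C\int_{A_Q^+}|\db\psi| .
$$
Finally, $\theta_Q+\theta_{\hat Q}=1$ on $A_Q^+$.
\end{proof}

\begin{theorem}\label{struct}
Let $d\ge1$, and let $\mathcal L$ be a linear space of polynomials of degree at most $k$ with $\dim\mathcal L>d$. Let $W=R_0,R_1,\dots,R_j=T$, $j\ge1$, be a cluster and its successive ancestors. Then there is $P\in\mathcal L$ with $\|P\|=1$ such that
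\begin{equation}\label{str}
N_W\omega_W^{a(k)}\le C\sum_{i=0}^j\lambda^{id}\Bigl(\sigma_{R_i}+\sum_{Q\in\ch R_i}t_Q(P)\Bigr)+C\lambda^{jd}N_T\sup_{A_T}|P(f)| .
\end{equation}
\end{theorem}

\begin{proof}
Put $F=P(f)\psi$ and let $z\in A_W^+$. Since $\phi_T(z)=1$,
\begin{equation}\label{cp}
F(z)=\frac1\pi\int\frac{(\phi_T\,P(f)\,\db\psi+F\,\db\phi_T)(\zeta)}{z-\zeta}.
\end{equation}
By \eqref{part}, $\phi_T=\sum_{i=0}^j\chi_i$. Here $\chi_i$ is the sum of $\theta_{R_i}$ and of the functions $\phi_Q$ with $Q\in\ch R_i$, $Q\ne R_{i-1}$; for $i=0$ all children are taken. For these $Q$,
\begin{equation}\label{sep}
|z-\zeta|\ge r_W/32,\quad \zeta\in U_Q.
\end{equation}

Fix $x\in W$. In the terms of \eqref{cp} which contain $\db\phi_T$ or $\chi_i$ with $i\ge1$, we substitute
$$
\frac1{z-\zeta}=-\sum_{l=0}^{d-1}\frac{(z-x)^l}{(\zeta-x)^{l+1}}+\Bigl(\frac{z-x}{\zeta-x}\Bigr)^d\frac1{z-\zeta}.
$$
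The finite sum contributes an entire function of $z$, namely a polynomial of degree less than $d$. It depends linearly on $P$. Since $\dim\mathcal L>d$, we can choose $P\in\mathcal L$, $\|P\|=1$, for which it vanishes.

We estimate what remains. For $i\ge1$ we have $|\zeta-x|\ge r_{R_i}/128$ on the support of $\theta_{R_i}$ and on the sets $U_Q$ occurring in $\chi_i$. For $i=j$ the same holds on $A_T$. Also $|z-x|\le Cr_W$. So for every $i\ge0$ the remaining kernel is at most $C\lambda^{id}/|z-\zeta|$ on the corresponding sets. It is holomorphic in $\zeta\in U_Q$. By \eqref{sep}, the term with $\phi_Q$ is therefore at most $C\lambda^{id}t_Q(P)/r_W$. For the terms with $\theta_{R_i}$ and $\db\phi_T$ we use that the integral of $1/|z-\zeta|$ over $z\in A_W^+$ is at most $Cr_W$.

Thus $r_W^{-1}\int_{A_W^+}|F|$ is bounded by the right-hand side of \eqref{str}. Lemma \ref{minmod} completes the proof.
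\end{proof}

\begin{corollary}\label{flat}
Let $a=a(d+1)$. If $T$ lies $j\ge1$ generations above $W$, then
\begin{equation}\label{G}
N_W\omega_W^a\le C_0\lambda^{jd}N_T+C_0\lambda^{-j(d+2)}e_T^*,\qquad C_0=C_0(\eta,d).
\end{equation}
\end{corollary}

\begin{proof}
Take $\mathcal L=\{P:\deg P\le d+1,\ u_T(P)=0\}$. By \eqref{t3}, each bracket in \eqref{str} is at most $C\lambda^{-j}\Sigma_T(P)$. By \eqref{t4} and \eqref{flux}, this is at most $C\lambda^{-j}(\sqrt{N_Te_T^*}+e_T^*)$. It remains to note that $2\lambda^{-j}\sqrt{N_Te_T^*}\le\lambda^{jd}N_T+\lambda^{-j(d+2)}e_T^*$.
\end{proof}

\section{A Hardy type inequality}\label{sechardy}

The first term in \eqref{G} can be absorbed by the left-hand side, unless $\psi$ is much smaller near $W$ than near its ancestors. Such clusters need a second application of Theorem \ref{struct}, with a different space $\mathcal L$.

We may assume that $f$ is not constant, so that $\omega_Q>0$ for all $Q$. Fix $d\ge13$ with
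\begin{equation}\label{choiced}
\lambda^{d-2}\le\kappa^2/2 ,
\end{equation}
and put
$$
a=a(d+1),\qquad K=3a,\qquad L=a(5K+d)+1 .
$$
These numbers depend only on $\eta$. Set
$$
y_Q=N_Q\omega_Q^K,\qquad Y_Q=N_Q\omega_Q^L\le y_Q,\qquad \ell_Q=1+\log(1/\omega_Q).
$$
We have to estimate $S=\sum_QY_Q$, which is a finite sum.

Let $0<\varepsilon\le1/2$. Denote by $W^{(j)}$ the ancestor of $W$ lying $j$ generations above it. We call $W$ \textit{light} if
\begin{equation}\label{light}
y_W\le\sum_{j\ge1}\lambda^{3j}\bigl(C_1e^*_{W^{(j)}}+\varepsilon Y_{W^{(j)}}\bigr),
\end{equation}
and \textit{heavy} otherwise. The constant $C_1=C_1(\eta)$ is chosen in the next lemma. No constant in this section depends on $\varepsilon$. By \eqref{count} and \eqref{sume},
\begin{equation}\label{sumlight}
\sum_{W\text{ light}}y_W\le C\int|\db\psi|+C\varepsilon S .
\end{equation}

\begin{lemma}\label{depth}
Let $C_1$ be sufficiently large. Suppose that $W_0=R$, that $W_i\in\ch W_{i-1}$ for $1\le i\le m$, and that $W_1,\dots,W_m$ are heavy. Then
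$$
m\le C\bigl(\ell_R+\log(1/\varepsilon)\bigr).
$$
\end{lemma}

\begin{proof}
Put $H=\lambda^{-m}\varepsilon\omega_R^L$. It is enough to show that $H^2\varepsilon\omega_R^L\le C$, and we may assume $H\ge1$.

Choose $i\in[1,m]$ which maximizes $\lambda^{-4i}N_{W_i}$, and let $W=W_i$. Since $W_m$ is heavy, $N_{W_m}\ge y_{W_m}>\varepsilon\lambda^{3m}\omega_R^LN_R$. Consequently
\begin{equation}\label{doub}
N_R\le\lambda^{-4i}N_W/H,\qquad N_{W^{(j)}}\le\lambda^{-4j}N_W\quad(1\le j\le i).
\end{equation}

Suppose first that $\omega_W^a\ge2C_0\lambda^{i(d-4)}/H$. Let $j_0\ge1$ be the least integer with $2C_0\lambda^{j_0(d-4)}\le\omega_W^a$, and let $j=\min(i,j_0)$. Apply \eqref{G} with $T=W^{(j)}$. By \eqref{doub}, the first term on the right is at most half of the left-hand side, both for $j=j_0$ and for $j=i$. Hence
$$
N_W\omega_W^a\le2C_0\lambda^{-j(d+2)}e_T^* .
$$
The minimality of $j_0$ gives $\omega_W^a\le C\lambda^{j(d-4)}$. Therefore
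$$
y_W=N_W\omega_W^{3a}\le C\lambda^{j(d-10)}e_T^*\le C\lambda^{3j}e_T^* .
$$
For large $C_1$ this is impossible, since $W$ is heavy.

So $\omega_W^a<2C_0\lambda^{i(d-4)}/H$. Apply \eqref{G} with $T=R$ and multiply by $\omega_W^{2a}$. We get
$$
y_W\le C\lambda^{3i}\bigl(N_R/H^2+e_R^*\bigr).
$$
On the other hand, $y_W>\lambda^{3i}(\varepsilon\omega_R^LN_R+C_1e_R^*)$. For large $C_1$ it follows that $H^2\varepsilon\omega_R^L\le C$.
\end{proof}

Clusters with $N_Q=0$ are light. So there are finitely many heavy clusters, and each has a light ancestor. For a light cluster $T$, let $Z(T)$ consist of $T$ and of the heavy clusters whose nearest light ancestor is $T$. These finite subtrees partition the tree. The sets $\partial Z(T)$ partition the family of light clusters.

\begin{lemma}\label{zone}
Let $T$ be light and $Z=Z(T)$. Then
$$
\sum_{W\in Z}Y_W\le C\log\frac1\varepsilon\ \Bigl(e(Z)+y_T+\sum_{Q\in\partial Z}(e_Q^*+y_Q)\Bigr).
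$$
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the space of polynomials of degree at most $5K+d$ which are divisible by $(w-p_T)^{5K}$. Its dimension is $d+1$.

Take $P\in\mathcal L$ with $\|P\|=1$, and $Q\in\partial Z$. Let $P_1$ be the Taylor polynomial of $P$ at $p_Q$ of degree $K-1$. Then $\|P_1\|\le C|p_Q-p_T|^{4K}$, and $|(P-P_1)(f)|\le C\omega_Q^K$ on $A_Q$. By \eqref{t3} and \eqref{t1},
\begin{equation}\label{tau}
t_Q(P)\le C\tau_Q,\qquad \tau_Q:=|p_Q-p_T|^{4K}|v_Q|+e_Q^*+y_Q .
\end{equation}

For $W\in Z$ let $\mu_W$ be the sum of $\sigma_W$ and of all $\tau_Q$ with $Q\in\ch W\cap\partial Z$. For $W=T$ we add $y_T$ to this sum. For $R\in Z$ put
$$
\mu(R)=\sum_{W\in Z,\ W\preceq R}\mu_W .
$$
By Lemma \ref{jump},
\begin{equation}\label{mu}
\mu(T)\le C\Bigl(e(Z)+y_T+\sum_{Q\in\partial Z}(e_Q^*+y_Q)\Bigr).
\end{equation}

Let $W\in Z$ lie $j\ge1$ generations below $T$. We apply Theorem \ref{struct} to $W$, $T$ and $\mathcal L$. By \eqref{tau} and repeated use of \eqref{t2}, the $i$-th bracket in \eqref{str} is at most $C\mu(W^{(i)})$. Also $N_T\sup_{A_T}|P(f)|\le Cy_T\le C\mu(T)$. Since $L=a(5K+d)+1$, we obtain
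$$
Y_W\le C\omega_W\sum_{i=0}^j\lambda^{id}\mu(W^{(i)}).
$$

Now sum over $W$, using \eqref{count} and \eqref{tc2}. We have $\omega_R^{\kappa^i}\le \exp(1-\kappa^i\ell_R)\le C\kappa^{-2i}\ell_R^{-2}$, so by \eqref{choiced}
$$
\sum_{W\in Z,\,W\ne T}Y_W\le C\sum_{R\in Z}\mu(R)\sum_{i\ge0}\lambda^{i(d-2)}\omega_R^{\kappa^i}
\le C\sum_{W\in Z}\mu_W\sum_{R\in Z,\ W\preceq R}\ell_R^{-2}.
$$
If $R\in Z$ lies $m$ generations above $W\in Z$, then $\ell_R\ge\max(1,cm-\log(1/\varepsilon))$ by Lemma \ref{depth}. Hence the last inner sum is at most $C\log(1/\varepsilon)$. Together with $Y_T\le\mu(T)$ and \eqref{mu}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hardy}]
Sum Lemma \ref{zone} over all light $T$. By \eqref{sume} and \eqref{sumlight},
$$
S\le C\log\frac1\varepsilon\ \Bigl(\int|\db\psi|+\varepsilon S\Bigr).
$$
Choosing $\varepsilon=\varepsilon(\eta)$ small, we get $S\le C\int|\db\psi|$.

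On $A_Q$ we have $\omega_f\le\omega_Q$ and $\rho\ge r_Q/8$. So the integral of $\omega_f^L|\psi|/\rho$ over $\bigcup_QA_Q$ is at most $8S$. The sets $\bigcup_QA_Q$ corresponding to $s=1,2,4,8$ cover $G$, and \eqref{hardyeq} follows.
\end{proof}

\section{Corona theorem. Square Cantor sets}\label{seccor}

\begin{proof}[Proof of Theorem \ref{main}]
After dividing $f$ and $\delta$ by $2$, we have $\delta\le|f|\le1/2$. We use the notation of Sect.~\ref{secdef} for this map, with $s=1$.

Fix an integer $K\ge L/\kappa$, with $L$ from Theorem \ref{hardy}. For $\psi\in C_c^\infty(G)$ put
$$
X_Q(\psi)=\frac{\omega_Q^K}{r_Q}\int_{V_Q}|\psi|\ \ge\ N_Q\omega_Q^K .
$$
By \eqref{tc1}, $\omega_Q^K\le C\sum_k\omega_{f_k}^L$ on $V_Q$. So Theorem \ref{hardy} gives
\begin{equation}\label{X}
\sum_QX_Q(\psi)\le C\int|\db\psi| .
\end{equation}
In the rest of the proof constants may depend on $\delta$. Each of them is at most $C(\eta,n)$ times a power of $1/\delta$ which depends only on $K$.

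We first construct a suitable $g^0$. Let $\chi:\bbR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$. For $p\in\bbC^n$ with $\delta\le|p|\le1/2$, and for $w\ne0$, define
$$
\Phi^p(w)=\chi\Bigl(\frac{|w-p|}\delta\Bigr)\frac{\bar p}{w\cdot\bar p}+\Bigl(1-\chi\Bigl(\frac{|w-p|}\delta\Bigr)\Bigr)\frac{\bar w}{|w|^2}.
$$
Then $w\cdot\Phi^p(w)=1$, and $\Phi^p$ is holomorphic for $|w-p|<\delta/4$. The map $\Phi^p$ and its gradient are bounded by $C$ for $|w|\ge\delta/2$.

Choose a cluster $T_0=E$ with $r_{T_0}$ so large that the oscillation of $f$ on $\{\rho\ge r_{T_0}/8\}$ is less than $\delta/16$. We declare $T_0$ \textit{principal}. If $T$ is principal, we also declare principal the maximal clusters $Q\preceq T$ with $|p_Q-p_T|\ge\delta/16$. For $Q\preceq T_0$ let $c(Q)=p_T$, where $T$ is the smallest principal cluster with $Q\preceq T$. Then $|p_Q-c(Q)|<\delta/16$. Set
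$$
g^0=(1-\phi_{T_0})\Phi^{c(T_0)}(f)+\sum_{Q\preceq T_0}\theta_Q\Phi^{c(Q)}(f).
$$
Clearly $|g^0|\le C$ and $f\cdot g^0=1$. Let $\mathcal P$ be the family of principal clusters other than $T_0$. Since $\Phi^{c(T_0)}(f)$ is holomorphic where $\phi_{T_0}\ne1$,
\begin{equation}\label{dg}
\db g^0=\sum_{Q\preceq T_0}\theta_Q\,\db\bigl[\Phi^{c(Q)}(f)\bigr]+\sum_{Q\in\mathcal P}\bigl(\Phi^{c(Q)}(f)-\Phi^{c(\hat Q)}(f)\bigr)\db\phi_Q .
\end{equation}
We pair \eqref{dg} with $\Psi\in C_c^\infty(G,\bbC^n)$.

In the first sum, the term with index $Q$ vanishes if $\omega_Q\le\delta/16$. Otherwise we use that $b=\db[\Phi^{c(Q)}(f)]$ satisfies $f\cdot b=0$ and $|b|\le C/r_Q$ on $V_Q$. By \eqref{alg}, the contribution of $Q$ is at most $C\sum_{j,k}X_Q(\psi_{jk})$.

In the second sum, again by \eqref{alg}, the contribution of $Q$ is the sum over $j,k$ of the integrals
$$
I_Q=\int\psi\,H(f)\,\db\phi_Q,\qquad \psi=\psi_{jk},\quad H=\Phi^{c(\hat Q)}_j\Phi^{c(Q)}_k .
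$$
Fix $j$ and $k$, and let $v_Q$, $e_Q$ correspond to this $\psi$. Recall that $A_Q\subset V_{\hat Q}$. If $\omega_{\hat Q}>\delta/16$, then $|I_Q|\le CX_{\hat Q}(\psi)$.

If $\omega_{\hat Q}\le\delta/16$, then $|p_Q-c(\hat Q)|<\delta/8$. So $H$ is holomorphic and bounded in the ball $|w-p_Q|<\delta/8$, while $|f-p_Q|\le\delta/16$ on $A_Q$. Let $P$ be the Taylor polynomial of $H$ at $p_Q$ of degree $K-1$. Then $\|P\|\le C$, and $|H(f)-P(f)|\le C\omega_Q^K$ on $A_Q$. Thus in both cases
$$
|I_Q|\le C\bigl(|v_Q|+X_Q(\psi)+X_{\hat Q}(\psi)\bigr).
$$

For a principal $T$, consider the subtree $Z$ of those $Q$ for which $T$ is the smallest principal cluster with $Q\preceq T$. These subtrees are disjoint, and the sets $\partial Z$ partition $\mathcal P$. On $\partial Z$ we have $|p_Q-p_T|\ge\delta/16$. So Lemma \ref{jump}, \eqref{sume} and \eqref{X} give
$$
\sum_{Q\in\mathcal P}|v_Q|\le C\sum_Q\bigl(e_Q+X_Q(\psi)\bigr)\le C\int|\db\psi| .
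$$

Collecting the estimates and using \eqref{X} once more, we find
$$
\Bigl|\int\Psi\cdot\db g^0\Bigr|\le C\sum_{j,k}\int|\db\psi_{jk}| .
$$
That is, $M\le C(\eta,n)\delta^{-\gamma(\eta)}$ in Problem \ref{pr}. Theorem \ref{dual} provides the required solution.
\end{proof}

\begin{example}[Square Cantor sets]
Let $E$ be given by \eqref{cantor} with $q=\sup q_k<1/2$. Take a chain in $E$ with distinct endpoints. Consider the smallest square of the construction which contains the whole chain, and let $l$ be its side. The chain visits at least two of the four corner squares, so one of its steps is at least $(1-2q)l$. Its endpoints are at distance at most $\sqrt2\,l$. Hence \eqref{ud} holds with $\eta=(1-2q)/\sqrt2$, and the corona theorem holds in $\bar\bbC\setminus E$.

By \cite{MTV}, such a set is non-removable exactly when $\sum_k(4^kq_1\cdots q_k)^{-2}<\infty$. Thus the result is non-trivial for $q_k=1/3$. It also applies to non-removable sets of dimension one, for instance when $4^kq_1\cdots q_k$ is comparable to $k$.
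\end{example}

\begin{corollary}
Let $E$ be a totally disconnected compact set. Assume that there is $c>0$ such that for all $x\in E$ and $0<r\le c$ some map $F:E\cap D(x,r)\to E$ satisfies
$$
c\,|y-y'|\le r\,|F(y)-F(y')|\le c^{-1}|y-y'| .
$$
Then the corona theorem holds in $\bar\bbC\setminus E$.
\end{corollary}

\begin{proof}
Suppose that \eqref{ud} fails for every $\eta$. Take a chain violating it with a small $\eta$, and put $r=\min(c,|x_m-x_0|)$. Stop the chain just before it first leaves $D(x_0,r)$ and apply $F$. As $\eta\to0$ we obtain chains in $E$ of diameter at least $c/2$ whose steps tend to zero. A Hausdorff limit of these chains is a non-degenerate continuum in $E$, which is impossible. So Theorem \ref{main} applies.
\end{proof}

By Koebe's distortion theorem, the corollary covers the totally disconnected Julia sets of hyperbolic polynomials and the limit sets of finitely generated Schottky groups.

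\end{document}
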